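\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[centering]{geometry}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}

\title{Einstein minimal Lagrangian submanifolds of complex space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine the closed Einstein minimal Lagrangian submanifolds of $\mathbb{CP}^n$ for every $n$. They are $\mathbb{RP}^n$, the Clifford torus, and the standard embeddings of $\mathrm{SU}(k)/\mathrm{SO}(k)$, $\mathrm{SU}(k)$, $\mathrm{SU}(2k)/\mathrm{Sp}(k)$ and $\mathrm{E}_6/\mathrm{F}_4$. No curvature bound and no sign of the Einstein constant is assumed. For $n\leq22$, we also obtain the local classification in all complex space forms.
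\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

A basic question in submanifold geometry is which Einstein metrics are induced by minimal immersions of a given type. For Lagrangian submanifolds of complex space forms, the first answer is due to Ejiri \cite{E}: a minimal Lagrangian submanifold of constant sectional curvature is totally geodesic or flat. This covers the Einstein metrics in dimensions $2$ and $3$. Hu, Li and Xing \cite{HLX}, working in the locally equivalent Legendrian setting, showed that the four-dimensional Einstein examples again have constant sectional curvature.

From dimension $5$ on there are further examples. They occur among the Lagrangian submanifolds of $\mathbb{CP}^n$ with parallel second fundamental form, which were classified by Naitoh \cite{N} (see also \cite{DLVW}). A closed minimal Lagrangian submanifold of $\mathbb{CP}^n(4)$ is known to be of this kind if its sectional curvature is nonnegative \cite{O,U}, or if $\mathrm{Ric}\geq\frac34(n-2)$ \cite{MRU}. Without such bounds, the classification of the Einstein ones has, to our knowledge, remained open for every $n\geq5$, even in the closed case.

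One obstacle is that the Einstein condition says nothing about the Weyl tensor. Problems in which the whole curvature tensor is prescribed have been solved by the \emph{Tsinghua principle} of Li, Vrancken and Wang. It combines the Codazzi equation with the Ricci identity so that the second derivatives of the second fundamental form cancel and an algebraic equation remains. Li, Vrancken, Wang and Yao \cite{LVWY} used it for the constant curvature hypersurfaces of $\mathbb{H}^2\times\mathbb{H}^2$. Cheng, Hu, Moruz and Vrancken \cite{CHMV2} used it for minimal Lagrangian immersions of products of two space forms; see also \cite{ALVW,CHMV1}. The present paper adapts this idea to the Einstein condition. We contract the Ricci identity with the second fundamental form itself before alternating, and the second derivatives then cancel even though the Weyl tensor is unknown.

Throughout, $\tilde M^n(4c)$ is a complex space form of holomorphic sectional curvature $4c$, and $M$ is a connected manifold of dimension $n\geq2$. We call $M$ \emph{Einstein} if its Ricci tensor is a constant multiple of the metric.

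Our first main result solves the problem for closed submanifolds of $\mathbb{CP}^n$.

\begin{theorem}\label{thm:1.1}
Let $x:M\to\mathbb{CP}^n$ be a minimal Lagrangian immersion of a closed manifold. Then $M$ is Einstein if and only if $x(M)$ is congruent to one of the following:
\begin{enumerate}
\item[(1)] the totally geodesic $\mathbb{RP}^n$ of Example \ref{exam:3.1};
\item[(2)] the Clifford torus of Example \ref{exam:3.2};
\item[(3)] the standard embedding of $\mathrm{SU}(k)/\mathrm{SO}(k)$, $\mathrm{SU}(k)$, $\mathrm{SU}(2k)/\mathrm{Sp}(k)$ $(k\geq3)$ or $\mathrm{E}_6/\mathrm{F}_4$, described in Example \ref{exam:3.3}.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) By means of the Hopf fibration, Theorem \ref{thm:1.1} also classifies the closed Einstein minimal Legendrian submanifolds of $\mathbb{S}^{2n+1}$. In particular, it classifies the special Lagrangian cones in $\mathbb{C}^{n+1}$ with smooth closed Einstein link.

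(ii) The Einstein condition cannot be relaxed to constant scalar curvature, as the minimal Lagrangian Berger sphere in $\mathbb{CP}^3$ of \cite{CDVV} shows.
\end{remark}

Our second main result needs no global hypothesis and allows any sign of $c$.

\begin{theorem}\label{thm:1.2}
Let $M$ be an Einstein minimal Lagrangian submanifold of $\tilde M^n(4c)$, not necessarily complete. If $n\leq22$, then either
\begin{enumerate}
\item[(1)] $M$ is totally geodesic; or
\item[(2)] $c>0$ and $M$ is locally congruent to one of the submanifolds in Examples \ref{exam:3.2} and \ref{exam:3.3}.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) Di Scala \cite{DS} conjectured that Einstein minimal submanifolds of Euclidean space are totally geodesic. Theorem \ref{thm:1.2} confirms this for special Lagrangian submanifolds of $\mathbb{C}^n$ with $n\leq22$.

(ii) We do not know whether Theorem \ref{thm:1.2} holds for $n\geq23$. Our estimates depend on the sign of the quadratic term in the Gauss equation, so they do not solve the analogous problem for affine hyperspheres (see \cite{CHMV1,HLV}).
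\end{remark}

Sect.~\ref{sect:2} fixes the notation, and Sect.~\ref{sect:3} describes the examples. In Sect.~\ref{sect:4} we derive the basic algebraic equation (Proposition \ref{prop:4.2}). In Sect.~\ref{sect:5} we use it to establish an integral formula (Proposition \ref{prop:5.4}), which gives Theorem \ref{thm:1.1}. In Sect.~\ref{sect:6} we deduce Theorem \ref{thm:1.2} from a maximum principle for formal solutions.

\section{Preliminaries}\label{sect:2}

\subsection{Minimal Lagrangian submanifolds}

Let $M$ be a minimal Lagrangian submanifold of $\tilde M^n(4c)$, with induced metric $g$, Levi-Civita connection $\nabla$ and second fundamental form $h$. All components refer to a local orthonormal frame $\{e_i\}$. Repeated indices are summed, and norms of tensors are taken over all ordered indices. The letter $c$ is never an index. With $J$ the complex structure, put
$$
K_{ijk}=g(h(e_i,e_j),Je_k),\qquad Q_{ijkl}=\nabla_iK_{jkl}.
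$$
The tensor $K$ is totally symmetric and trace-free. By the Codazzi equation, so is $Q$. In particular, $\nabla_iK_{ijk}=0$.

We write $K_i$ and $Q_{ij}$ for the symmetric matrices $(K_{iab})$ and $(Q_{ijab})$, and similarly for other symmetric tensors. With $(X\wedge Y)Z=g(Y,Z)X-g(X,Z)Y$, the Gauss equation reads
\begin{equation}\label{eqn:gauss}
R_{ab}:=R(e_a,e_b)=c\,e_a\wedge e_b+[K_a,K_b].
\end{equation}
Hence $\mathrm{Ric}_{ij}=(n-1)c\,\delta_{ij}-\tr(K_iK_j)$. The Ricci identity for $K$ is
\begin{equation}\label{eqn:ricci}
\begin{aligned}
\Psi_{ab;ijk}&:=\nabla_aQ_{bijk}-\nabla_bQ_{aijk}=(R_{ab}\cdot K)_{ijk}\\
&\phantom{:}=-K(R_{ab}e_i,e_j,e_k)-K(e_i,R_{ab}e_j,e_k)-K(e_i,e_j,R_{ab}e_k).
\end{aligned}
\end{equation}

\subsection{Notation for Einstein submanifolds}

Suppose that $M$ is Einstein and not totally geodesic. Then $\tr(K_iK_j)$ is a positive constant multiple of $\delta_{ij}$. After rescaling the ambient metric, which preserves the sign of $c$, we may assume that
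\begin{equation}\label{eqn:einstein}
\tr(K_iK_j)=\delta_{ij},\quad\text{or equivalently}\quad K_aK_a=\mathrm{Id}.
\end{equation}
This normalization is in force in Sects.~\ref{sect:4}--\ref{sect:6}. Define
\begin{gather*}
\Theta_{ijk}=\tr(K_iK_jK_k),\qquad B_{ijkl}=\tr(K_iK_jK_kK_l),\qquad P_{ij,kl}=\tr(Q_{ij}Q_{kl}),\\
N_{ij,kl}=\tr(K_iK_jQ_{kl}),\qquad \Omega_{ijkl}=K_{iab}\nabla_aQ_{bjkl}.
\end{gather*}
The tensor $\Theta$ is totally symmetric, and $\Theta_i=K_aK_iK_a$. The tensor $B$ is invariant under cyclic permutation and reversal of its indices, and $B_{ijkl}=(K_aK_jK_kK_a)_{il}$. Both $P$ and $N$ are symmetric within each pair of indices, and $\Omega_{ijkl}$ is symmetric and trace-free in $j,k,l$. We also have
\begin{equation}\label{eqn:dTheta}
\nabla_m\Theta_{ijk}=N_{jk,mi}+N_{ik,mj}+N_{ij,mk}.
\end{equation}
For symmetric $3$-tensors $U$ and $V$, put
$$
(U*V)_{ij,kl}=U_{ija}V_{kla},\qquad T(U)=P_{ik,jl}(U*K)_{ij,kl}.
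$$
Finally, we introduce the functions
$$
A=|Q|^2,\qquad u=-T(K),\qquad v=T(\Theta),\qquad w=T(\Delta K).
$$

\subsection{Two operators on bivectors}

Identify $\Lambda^2TM$ with the skew-symmetric matrices, and declare $\{e_i\wedge e_j\}_{i<j}$ orthonormal. Let $\varphi$ and $\psi$ be the restrictions to $\Lambda^2TM$ of $K_a\otimes K_a$ and $Q_{ab}\otimes Q_{ab}$. These are self-adjoint, and
\begin{equation}\label{eqn:entries}
\begin{gathered}
\varphi_{ij,kl}=(K*K)_{ik,jl}-(K*K)_{il,jk},\qquad \psi_{ij,kl}=P_{ik,jl}-P_{il,jk},\\
(\varphi^2)_{ij,kl}=B_{ijlk}-B_{ijkl}.
\end{gathered}
\end{equation}
Equation \eqref{eqn:gauss} says that $R_{ab}=(c+\varphi)(e_a\wedge e_b)$. If an operator $\sum L\otimes L'$ commutes with the exchange of the two factors, then its trace on $\Lambda^2TM$ is
\begin{equation}\label{eqn:trace}
\tfrac12\sum\big(\tr L\,\tr L'-\tr(LL')\big).
\end{equation}

\section{Some canonical examples}\label{sect:3}

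\begin{example}\label{exam:3.1}
The real points of $\mathbb{CP}^n$ form a totally geodesic Lagrangian submanifold $\mathbb{RP}^n$.
\end{example}

\begin{example}\label{exam:3.2}
The Clifford torus $\{[z_0:\cdots:z_n]\mid |z_0|=\cdots=|z_n|\}$ is a flat minimal Lagrangian submanifold of $\mathbb{CP}^n$.
\end{example}

\begin{example}\label{exam:3.3}
Let $k\geq3$. Consider the following representations on $\mathbb{C}^{n+1}$, each with a distinguished vector.
$$
\begin{array}{c|c|c|c}
\text{group}&\text{representation}&\text{vector}&n+1\\ \hline
\mathrm{SU}(k)&S^2\mathbb{C}^k&\text{identity matrix}&k(k+1)/2\\
\mathrm{SU}(k)\times\mathrm{SU}(k)&\mathbb{C}^k\otimes\mathbb{C}^k&\text{identity matrix}&k^2\\
\mathrm{SU}(2k)&\Lambda^2\mathbb{C}^{2k}&\text{standard symplectic matrix}&k(2k-1)\\
\mathrm{E}_6&\mathrm{Herm}_3(\mathbb{O})\otimes\mathbb{C}&\text{identity matrix}&27
\end{array}
$$
The orbits of the corresponding points of $\mathbb{CP}^n$ are minimal Lagrangian submanifolds with $Q=0$ (see \cite{N,DLVW}). They are finitely covered by $\mathrm{SU}(k)/\mathrm{SO}(k)$, $\mathrm{SU}(k)$, $\mathrm{SU}(2k)/\mathrm{Sp}(k)$ and $\mathrm{E}_6/\mathrm{F}_4$, respectively, and are called the standard embeddings of these spaces. As irreducible locally symmetric spaces, they are Einstein.
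\end{example}

Known results reduce both theorems to proving that $Q=0$.

\begin{lemma}\label{lemma:3.4}
Let $M$ be an Einstein minimal Lagrangian submanifold of $\tilde M^n(4c)$ with $Q=0$ and $K\neq0$. Then $c>0$, and $M$ is locally congruent to one of the submanifolds in Examples \ref{exam:3.2} and \ref{exam:3.3}.
\end{lemma}

\begin{proof}
For $Q=0$, the Simons formula of Chen and Ogiue \cite{CO} becomes
$$
(n+1)c|K|^2=\sum_{a,b}\big((\tr K_aK_b)^2+|[K_a,K_b]|^2\big).
$$
Thus $c>0$. By \cite{N,DLVW}, a Lagrangian submanifold of $\mathbb{CP}^n$ with $Q=0$ and $K\neq0$ is locally a standard embedding or a Calabi product. A Calabi product has a one-dimensional Riemannian factor. If it is Einstein, it is therefore Ricci-flat, and hence flat because it is locally symmetric. A flat minimal Lagrangian submanifold of $\mathbb{CP}^n$ is locally congruent to the Clifford torus (see \cite{E} and the Main Theorem of \cite{CHMV2}).
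\end{proof}

\section{The Tsinghua principle for Einstein metrics}\label{sect:4}

We first differentiate the Einstein condition.

\begin{lemma}\label{lemma:4.1}
The following equations hold:
\begin{gather}
K_{kab}Q_{abij}=0,\label{eqn:KQ}\\
K_{kab}\nabla_lQ_{abij}=-P_{ij,kl},\label{eqn:KdQ}\\
(\Delta K)_{ijk}=\Psi_{ai;ajk}=\big((n+1)c-3\big)K_{ijk}+2\Theta_{ijk}.\label{eqn:simons}
\end{gather}
\end{lemma}

\begin{proof}
The tensor $\tr(Q_{ij}K_k)$ is symmetric in $i,j$ by the Codazzi equation, and skew-symmetric in $j,k$ by \eqref{eqn:einstein}. Hence it vanishes, which is \eqref{eqn:KQ}. Differentiating gives \eqref{eqn:KdQ}.

Equation \eqref{eqn:simons} is the Simons identity. Its first equality holds because $Q$ is trace-free. The second follows from \eqref{eqn:ricci}, since \eqref{eqn:gauss} and \eqref{eqn:einstein} give
$$
R_{ai}e_a=\big(1-(n-1)c\big)e_i,\qquad K(e_a,R_{ai}e_j,e_k)=(1-c)K_{ijk}-\Theta_{ijk}.
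$$
\end{proof}

We can now eliminate the second derivatives of $K$ from the Ricci identity.

\begin{proposition}\label{prop:4.2}
We have
\begin{equation}\label{eqn:star}
\begin{aligned}
\Omega_{ijkl}+P_{ik,jl}={}&2B_{ijkl}-(\Theta*K)_{ij,kl}-(\Theta*K)_{ik,jl}-(\Theta*K)_{il,jk}\\
&+(1-c)(K*K)_{ik,jl}+c(K*K)_{ij,kl}+c(K*K)_{il,jk}\\
&-c(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{jk}).
\end{aligned}
\end{equation}
Consequently,
\begin{equation}\label{eqn:key}
\psi=c+(1-2c)\varphi-2\varphi^2=(c+\varphi)(1-2\varphi).
\end{equation}
\end{proposition}

\begin{proof}
We evaluate $K_{iab}\Psi_{ak;bjl}$ twice. By the definition of $\Psi$ and \eqref{eqn:KdQ}, it equals $\Omega_{ijkl}+P_{ik,jl}$. By the Ricci identity, it equals
$$
-K(R_{ak}K_ae_i,e_j,e_l)-K(K_ae_i,R_{ak}e_j,e_l)-K(K_ae_i,e_j,R_{ak}e_l).
$$
From \eqref{eqn:gauss} and \eqref{eqn:einstein} we get
\begin{align*}
R_{ak}K_ae_i&=\Theta_ke_i+(c-1)K_ke_i,\\
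K(K_ae_i,R_{ak}e_j,e_l)&=c\,\delta_{il}\delta_{jk}-c(K*K)_{ij,kl}+(\Theta*K)_{il,jk}-B_{ijkl}.
\end{align*}
The third term is obtained from the second by exchanging $j$ and $l$. This proves \eqref{eqn:star}.

Now alternate \eqref{eqn:star} in $k$ and $l$. The term $\Omega$ and the terms containing $\Theta$ drop out. By \eqref{eqn:entries}, what remains is \eqref{eqn:key}.
\end{proof}

\begin{lemma}\label{lemma:4.3}
We have
\begin{gather}
\tr\psi=-\tfrac12A,\qquad \tr(\psi\varphi)=\tfrac12u,\qquad \tr(\nabla_m\varphi\,\nabla_m\varphi)=A+2u,\label{eqn:traces}\\
-\tfrac12A\leq u\leq\tfrac16A,\label{eqn:u}\\
|\Psi|^2=6(u-cA),\label{eqn:Psi}\\
\tfrac14\Delta A=\big(3-(n+1)c\big)A+6u-|\Delta K|^2.\label{eqn:DeltaA}
\end{gather}
\end{lemma}

\begin{proof}
Note that $\nabla_m\varphi=K_a\otimes Q_{ma}+Q_{ma}\otimes K_a$, and that
$$
\tr(Q_{ab}K_pQ_{ab}K_p)=\tr(K_aK_bQ_{ma}Q_{mb})=T(K)=-u.
$$
So \eqref{eqn:traces} follows from \eqref{eqn:trace} and \eqref{eqn:KQ}. Its last formula gives $u\geq-A/2$.

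Let $H_{ijklm}=Q_{ijka}K_{alm}$. Its total symmetrization $\bar H$ is the mean of ten terms, one for each choice of the two free indices carried by $K$. The inner product of $H$ with such a term is $A$ if this pair is $\{l,m\}$. It is $-u$ for the six pairs that share one index with $\{l,m\}$, and it is $0$ for the other three by \eqref{eqn:KQ}. Hence $10|\bar H|^2=A-6u$, and \eqref{eqn:u} follows.

For a skew-symmetric matrix $\xi$, \eqref{eqn:einstein} gives
$$
|\xi\cdot K|^2=-3\tr(\xi^2)+6\tr(K_a\xi K_a\xi)=6\langle(1-2\varphi)\xi,\xi\rangle.
$$
Take $\xi=R_{ab}$ and sum over $a,b$. By \eqref{eqn:key} and \eqref{eqn:traces},
$$
|\Psi|^2=12\tr\big((c+\varphi)^2(1-2\varphi)\big)=12\tr\big((c+\varphi)\psi\big)=6(u-cA).
$$

Finally, $|K|^2=n$, so \eqref{eqn:simons} gives
$$
A=-\langle\Delta K,K\rangle=\big(3-(n+1)c\big)n-2\langle\Theta,K\rangle.
$$
By \eqref{eqn:dTheta}, $\nabla_m\langle\Theta,K\rangle=4Q_{mijk}\Theta_{ijk}$ and $Q_{mijk}\nabla_m\Theta_{ijk}=-3u$. Therefore $\Delta A=-8\langle\Delta K,\Theta\rangle+24u$. By \eqref{eqn:simons} again,
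$$
2\langle\Delta K,\Theta\rangle=|\Delta K|^2+\big((n+1)c-3\big)A,
$$
and \eqref{eqn:DeltaA} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:1.1}}\label{sect:5}

Formula \eqref{eqn:DeltaA} is a second-order Simons identity, in the spirit of Peng and Terng \cite{PT}. It suffices in low dimensions (see Sect.~\ref{sect:6}). To treat all dimensions, we differentiate \eqref{eqn:key} and remove the new second derivatives by integration by parts.

Let $\bar P_{ijkl}=\frac13(P_{ij,kl}+P_{ik,jl}+P_{il,jk})$ be the total symmetrization of $P$, and put $\Xi=\Omega+\bar P$. We need the following functions:
\begin{align*}
\beta_1&=P_{ij,kl}B_{ijkl}=|N|^2,& \beta_2&=P_{ik,jl}B_{ijkl},\\
\nu_1&=N_{ij,kl}N_{ik,jl},& \nu_2&=N_{ij,kl}N_{kl,ij},\\
\mu&=Q_{mijk}Q_{mabp}K_{iaq}K_{jbr}K_{kps}K_{qrs},& \omega&=\langle\Omega,P\rangle=\langle\Omega,\bar P\rangle,\\
E&=\tfrac12|K*\Theta-\Theta*K|^2,& F&=\tr(\psi^2),\\
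X&=(\nabla_mQ_{ijab})K_{ikp}Q_{klab}Q_{mjlp},& G&=\tr(\nabla_m\psi\,\nabla_m\varphi).
\end{align*}
By \eqref{eqn:entries},
\begin{equation}\label{eqn:PF}
P_{ij,kl}P_{ik,jl}=|P|^2-2F,\qquad |P|^2=|\bar P|^2+\tfrac43F.
\end{equation}

\begin{lemma}\label{lemma:5.1}
At every point of $M$,
\begin{align}
\beta_2&=\beta_1+F+\tfrac c2A-\tfrac12(1-2c)u,\label{eqn:p1}\\
\omega+|\bar P|^2&=2\beta_1+\tfrac23F-2v-u-cA,\label{eqn:p2}\\
2\langle\Omega,B\rangle&=|\Xi|^2-2\beta_1-\tfrac23F-v+c(A-u),\label{eqn:p3}\\
\Omega_{ijkl}(K*\Theta)_{ik,jl}&=E-v,\label{eqn:p4}\\
G&=-|P|^2-2X,\label{eqn:p5}\\
G&=(1-2c)(A+2u)+4(\beta_2-v+\mu-\nu_1).\label{eqn:p6}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eqn:entries}, $2\tr(\psi\varphi^2)=\beta_1-\beta_2$. Multiplying \eqref{eqn:key} by $\psi$, taking the trace and using \eqref{eqn:traces}, we get \eqref{eqn:p1}.

Let $U$ be a symmetric $3$-tensor. Equations \eqref{eqn:KQ} and \eqref{eqn:KdQ} give
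\begin{equation}\label{eqn:pairings}
\langle\bar P,U*K\rangle=\tfrac23T(U),\qquad
\langle\Omega,U*K\rangle=-K_{iab}U_{ijp}P_{bj,pa}=-T(U).
\end{equation}
Also $\bar P_{iikk}=\frac23A$. Taking the inner product of \eqref{eqn:star} with $\bar P$ and with $\Omega$, we find
\begin{align*}
\omega+|\bar P|^2&=\tfrac23(2\beta_1+\beta_2)-2v-\tfrac23(1+c)u-\tfrac43cA,\\
|\Omega|^2+\omega&=2\langle\Omega,B\rangle+3v+(1+c)u.
\end{align*}
The first equation and \eqref{eqn:p1} give \eqref{eqn:p2}. Since $|\Omega|^2+\omega=|\Xi|^2-(\omega+|\bar P|^2)$, the second then gives \eqref{eqn:p3}.

The tensor $S_{ijkl}=(K*\Theta-\Theta*K)_{ik,jl}$ changes sign under each of the permutations $(ij)(kl)$ and $(il)(jk)$. Every term of \eqref{eqn:star} other than $\Omega_{ijkl}$ and $(\Theta*K)_{ik,jl}$ is fixed by one of these permutations, and is therefore orthogonal to $S$. Thus
$$
\langle\Omega,S\rangle=-(\Theta*K)_{ik,jl}S_{ijkl}=\tfrac12|S|^2=E.
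$$
Together with \eqref{eqn:pairings}, this proves \eqref{eqn:p4}.

Next, $\nabla_m\psi=(\nabla_mQ)_{ab}\otimes Q_{ab}+Q_{ab}\otimes(\nabla_mQ)_{ab}$. By \eqref{eqn:trace} and \eqref{eqn:KQ},
$$
G=\tr\big((\nabla_mQ)_{ab}K_p\big)\tr(Q_{ab}Q_{mp})-2\tr\big((\nabla_mQ)_{ab}K_pQ_{ab}Q_{mp}\big).
$$
In view of \eqref{eqn:KdQ}, this is \eqref{eqn:p5}.

On the other hand, differentiating \eqref{eqn:key} and using \eqref{eqn:traces} gives
$$
G=(1-2c)(A+2u)-4\tr(\varphi\,\nabla_m\varphi\,\nabla_m\varphi).
$$
By \eqref{eqn:trace},
\begin{align*}
\tr(\varphi\,\nabla_m\varphi\,\nabla_m\varphi)={}&\tr(K_pK_aK_b)\tr(K_pQ_{ma}Q_{mb})+\tr(K_pK_aQ_{mb})\tr(K_pQ_{ma}K_b)\\
&-\tr(K_pK_aK_bK_pQ_{ma}Q_{mb})-\tr(K_pK_aQ_{mb}K_pQ_{ma}K_b)\\
={}&v+\nu_1-\beta_2-\mu,
\end{align*}
where the four terms correspond in the order written. This proves \eqref{eqn:p6}.
\end{proof}

\begin{lemma}\label{lemma:5.2}
At every point of $M$,
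$$
2\nu_1\leq\beta_1+\nu_2,\qquad 2w\leq25|P|^2+\tfrac1{25}|\Delta K|^2,\qquad |\Xi|^2\leq\tfrac52(u-cA).
$$
\end{lemma}

\begin{proof}
Let $N'_{ij,kl}=N_{ij,kl}+N_{kl,ij}$. Then $4\nu_1=N'_{ij,kl}N'_{ik,jl}\leq|N'|^2=2\beta_1+2\nu_2$. The second inequality holds because $|w|\leq|P|\,|(\Delta K)*K|=|P|\,|\Delta K|$, by \eqref{eqn:einstein}.

For $1\leq r\leq5$, let $Z_r$ be the $5$-tensor $\nabla Q$ with its derivative index placed in the $r$-th slot. Then $|Z_r-Z_s|^2=|\Psi|^2$ for $r\neq s$. It follows that
$$
\Big|\sum_r t_rZ_r\Big|^2=\tfrac12|\Psi|^2\sum_r t_r^2\qquad\text{whenever }\sum_r t_r=0.
$$
In particular, $Z=\frac12(Z_1+Z_2)-\frac13(Z_3+Z_4+Z_5)$ satisfies $|Z|^2=\frac5{12}|\Psi|^2$. By \eqref{eqn:KdQ}, $K_{iab}Z_{abjkl}=\Xi_{ijkl}$. The matrices $K_i$ are orthonormal, so Bessel's inequality gives $|\Xi|^2\leq|Z|^2$. Now apply \eqref{eqn:Psi}.
\end{proof}

We write $f_1\equiv f_2$ if $f_1-f_2$ is the divergence of a vector field on $M$.

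\begin{lemma}\label{lemma:5.3}
We have
\begin{align}
2X&\equiv2F-|P|^2-w,\label{eqn:d1}\\
X&\equiv-2\omega+2(\mu-\nu_1)-2cu,\label{eqn:d2}\\
\mu+2\nu_1&\equiv-\langle\Omega,B\rangle,\label{eqn:d3}\\
v&\equiv2\nu_1+\nu_2+E.\label{eqn:d4}
\end{align}
\end{lemma}

\begin{proof}
(i) The divergence of $V_m=P_{ij,kl}K_{ikp}Q_{mjlp}$ is $2X+P_{ij,kl}P_{ik,jl}+w$. With \eqref{eqn:PF}, this gives \eqref{eqn:d1}.

(ii) The divergence of $V_i=K_{ikp}Q_{klab}Q_{abmj}Q_{mjlp}$ is $2\omega+X_0$, where
$$
X_0=(\nabla_iQ_{mjab})K_{ikp}Q_{klab}Q_{mjlp}.
$$
Moreover, $X-X_0=\Psi_{mi;jab}K_{ikp}Q_{klab}Q_{mjlp}$. Expand $\Psi$ by \eqref{eqn:ricci}. The first term contributes nothing, by \eqref{eqn:KQ}, and the other two contribute equally. Hence
\begin{align*}
X-X_0=-2\big(&c\,\delta_{ia}K_{jbm}-c\,\delta_{ma}K_{jbi}\\
&+K_{jbq}K_{qmr}K_{ria}-K_{jbq}K_{qir}K_{rma}\big)K_{ikp}Q_{klab}Q_{mjlp}.
\end{align*}
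Apart from their coefficients, the four contractions are $0$, $-u$, $N_{br,pl}N_{rp,bl}=\nu_1$ and $\mu$. Thus $X-X_0=-2cu-2\nu_1+2\mu$, which gives \eqref{eqn:d2}.

(iii) Let $V_m=K_{mia}Q_{ajkl}B_{ijkl}$. In its divergence, the derivative of $Q$ contributes $\langle\Omega,B\rangle$. The derivative of the factor $K_i$ of $B_{ijkl}$ contributes $0$, by \eqref{eqn:KQ}. The factors $K_j$ and $K_l$ each contribute
$$
K_{mia}Q_{ajkl}K_{ipq}Q_{mjqr}K_{krs}K_{lsp}=N_{ap,jr}N_{rp,aj}=\nu_1.
$$
The factor $K_k$ contributes $K_{mia}Q_{ajkl}K_{ipq}K_{jqr}Q_{mkrs}K_{lsp}=\mu$. This gives \eqref{eqn:d3}.

(iv) Let $V_m=N_{mp,jl}\Theta_{jlp}=K_{mia}K_{pik}Q_{ajkl}\Theta_{jlp}$. In its divergence, the derivative of $K_{pik}$ contributes $0$ by \eqref{eqn:KQ}. The derivative of $Q$ contributes $E-v$ by \eqref{eqn:p4}, and that of $\Theta$ contributes $2\nu_1+\nu_2$ by \eqref{eqn:dTheta}. This gives \eqref{eqn:d4}.
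\end{proof}

\begin{proposition}\label{prop:5.4}
If $M$ is closed, then
\begin{equation}\label{eqn:integral}
\begin{aligned}
0=\int_M\Big\{&(7-4c)A+(20+4c)u-24|\Xi|^2+25|P|^2-2w\\
&+8F+36E+36(\beta_1+\nu_2-2\nu_1)\Big\}.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We compute $G$ modulo divergences in three ways. First, \eqref{eqn:p5} and \eqref{eqn:d1} give
\begin{equation}\label{eqn:G1}
G\equiv w-2F.
\end{equation}
By \eqref{eqn:d3} and \eqref{eqn:p3},
\begin{equation}\label{eqn:mu}
\mu-\nu_1\equiv\beta_1-3\nu_1-\tfrac12|\Xi|^2+\tfrac13F+\tfrac12v+\tfrac c2(u-A).
\end{equation}
Second, inserting \eqref{eqn:p1} and \eqref{eqn:mu} into \eqref{eqn:p6}, we obtain
\begin{equation}\label{eqn:G2}
G\equiv(1-2c)A+2cu-2v+8\beta_1-12\nu_1-2|\Xi|^2+\tfrac{16}3F.
\end{equation}
Third, \eqref{eqn:p5} and \eqref{eqn:d2} give $G\equiv-|P|^2+4\omega-4(\mu-\nu_1)+4cu$. By \eqref{eqn:PF}, \eqref{eqn:p2} and \eqref{eqn:mu}, this becomes
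\begin{equation}\label{eqn:G3}
G\equiv-2cA+(2c-4)u-10v+4\beta_1+12\nu_1+2|\Xi|^2-5|\bar P|^2.
\end{equation}
The combination $7\times\eqref{eqn:G2}-5\times\eqref{eqn:G3}-2\times\eqref{eqn:G1}$ reads
$$
0\equiv(7-4c)A+(20+4c)u+36(v+\beta_1-4\nu_1)-24|\Xi|^2+25|\bar P|^2+\tfrac{124}3F-2w.
$$
Replace $v$ by means of \eqref{eqn:d4}. By \eqref{eqn:PF}, $25|\bar P|^2+\frac{124}3F=25|P|^2+8F$. Integration now yields \eqref{eqn:integral}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:1.1}]
The listed submanifolds are Einstein, by Sect.~\ref{sect:3}. Conversely, let $M$ be closed, Einstein and not totally geodesic, normalized by \eqref{eqn:einstein}. Since $E,F\geq0$, Proposition \ref{prop:5.4} and Lemma \ref{lemma:5.2} give
$$
0\geq\int_M\Big\{(7+56c)A+(4c-40)u-\tfrac1{25}|\Delta K|^2\Big\}.
$$
As $c>0$, \eqref{eqn:u} and \eqref{eqn:Psi} show that $0\leq u\leq A/6$. Integrating \eqref{eqn:DeltaA} then gives $\int_M|\Delta K|^2\leq4\int_MA$. Therefore
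$$
0\geq\Big(7-\frac{40}6-\frac4{25}\Big)\int_MA=\frac{13}{75}\int_M|Q|^2,
$$
and $Q=0$. By Lemma \ref{lemma:3.4} and the analyticity of minimal submanifolds, $x(M)$ lies, up to congruence, in one of the submanifolds of Examples \ref{exam:3.2} and \ref{exam:3.3}. It is open and closed there, so it is the whole submanifold.
\end{proof}

\section{Proof of Theorem \ref{thm:1.2}}\label{sect:6}

In this section $c$ has any sign, and $M$ need not be complete.

\subsection{A differential inequality}

\begin{lemma}\label{lemma:6.1}
If $2\leq n\leq22$, then $\Delta A\geq\frac23A$.
\end{lemma}

\begin{proof}
For a trace-free symmetric $3$-tensor $U$, put $\Psi^U_{ab}=(e_a\wedge e_b)\cdot U$. Expanding this action and using \eqref{eqn:simons}, we get
$$
\langle\Psi,\Psi^U\rangle=6\Psi_{ai;ajk}U_{ijk}=6\langle\Delta K,U\rangle,\qquad
|\Psi^U|^2=6\Psi^U_{ai;ajk}U_{ijk}=6(n+1)|U|^2.
$$
Take $U=\Delta K$. The Cauchy--Schwarz inequality and \eqref{eqn:Psi} give
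$$
|\Delta K|^2\leq\tfrac{n+1}6|\Psi|^2=(n+1)(u-cA).
$$
So \eqref{eqn:DeltaA} implies $\frac14\Delta A\geq3A-(n-5)u$. By \eqref{eqn:u}, the right-hand side is at least $\frac{23-n}6A$ for $n\geq5$, and at least $\frac32A$ for $2\leq n\leq4$.
\end{proof}

\subsection{A maximum principle for formal solutions}

On an incomplete manifold, $A$ need not attain a maximum. We shall instead maximize it over all power series solutions of the structure equations.

Fix $n$ and $c$. In coordinates $x_1,\dots,x_n$, take as unknowns the coefficients of the frame $\{e_i\}$, those of its dual coframe, and the symmetric trace-free array $K_{ijk}$. The duality relations, the Codazzi equation, \eqref{eqn:gauss} and \eqref{eqn:einstein} are polynomial equations, with constant real coefficients, in the unknowns and their partial derivatives.

A solution in $\mathbb{R}[[x_1,\dots,x_n]]$ is called a \emph{formal solution}. The Taylor series of $M$ at any point is an example. The identities of Sect.~\ref{sect:4} hold for formal solutions, with the same proofs. The inequalities \eqref{eqn:u} and Lemma \ref{lemma:6.1} hold for their values at the origin.

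\begin{lemma}\label{lemma:6.2}
If formal solutions exist, then one of them maximizes $A(0)$.
\end{lemma}

\begin{proof}
Let $\mathcal P_k$ be the space of linear combinations of complete contractions of products of $K,\nabla K,\dots,\nabla^kK$, constants included. By \eqref{eqn:simons}, \eqref{eqn:gauss} and the Ricci identities, $\Delta\nabla^kK$ is a universal polynomial in $K,\dots,\nabla^kK$. Hence
$$
\Delta\mathcal P_{k-1}\subset\mathcal P_k,\qquad \Delta|\nabla^kK|^2-2|\nabla^{k+1}K|^2\in\mathcal P_k.
$$
Starting from $|K|^2=n$, induction shows that $|\nabla^{k+1}K|^2$ equals a universal element of $\mathcal P_k$. Thus $|\nabla^kK|(0)\leq C_k(n,c)$ for all formal solutions and all $k$.

Without changing $A(0)$, any formal solution can be written in normal coordinates and a radially parallel frame. Its Taylor coefficients are then universal polynomials in the components of the tensors $\nabla^kR(0)$ and $\nabla^kK(0)$. So each coefficient is bounded independently of the solution. By a diagonal argument, a maximizing sequence has a subsequence that converges coefficientwise. The limit is a formal solution, because each coefficient of each equation involves only finitely many coefficients of the unknowns.
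\end{proof}

We use two known results from algebra.
\begin{enumerate}
\item[(a)] \emph{Structure theorem for differential algebras} \cite[Theorem 1]{T}. Let $\mathcal S$ be an integral domain over $\mathbb{R}$ with finitely many commuting $\mathbb{R}$-linear derivations, generated by finitely many elements and all their derivatives. Then there are a finitely generated subalgebra $\mathcal B$, a nonzero $f\in\mathcal B$, and a set $\mathcal Y\subset\mathcal S$ algebraically independent over $\mathcal B$, such that $\mathcal S[1/f]=\mathcal B[1/f][\mathcal Y]$.
\item[(b)] \emph{Artin--Lang theorem} \cite[Theorem 4.1.2]{BCR}. A finitely generated $\mathbb{R}$-subalgebra of a real closed extension field of $\mathbb{R}$ admits an $\mathbb{R}$-algebra homomorphism to $\mathbb{R}$.
\end{enumerate}

\begin{proposition}\label{prop:6.3}
A formal solution that maximizes $A(0)$ satisfies $\Delta A(0)\leq0$.
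\end{proposition}

\begin{proof}
Let $A_0$ be the maximum, and suppose that $\Delta A(0)>0$. Then either $dA(0)\neq0$, or $dA(0)=0$ and the Hessian of $A$ at $0$ has a positive eigenvalue. In both cases, after a linear change of coordinates, the series $A(x_1,0,\dots,0)-A_0$ is nonzero and its first nonzero coefficient is positive. Order the field $\mathbb{R}((x_1))\cdots((x_n))$ by taking each variable positive and infinitesimal over the preceding field. In this ordering, $A-A_0>0$.

Let $\mathcal S\subset\mathbb{R}[[x_1,\dots,x_n]]$ be the $\mathbb{R}$-algebra generated by the components of the solution and all their partial derivatives. It contains $A$. Choose $\mathcal B$, $f$ and $\mathcal Y$ as in (a). After moving finitely many elements of $\mathcal Y$ into $\mathcal B$, we may assume that $A\in\mathcal B[1/f]$.

Apply (b) to the subalgebra $\mathcal B[1/f,(A-A_0)^{-1/2}]$ of the real closure of our ordered field. By restriction, we get a homomorphism $\lambda:\mathcal B[1/f]\to\mathbb{R}$ with $\lambda(A)>A_0$. Extend it to $\mathcal S[1/f]$ by sending $\mathcal Y$ to $0$. The map
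$$
\mathcal S\longrightarrow\mathbb{R}[[x_1,\dots,x_n]],\qquad s\longmapsto\sum_\alpha\lambda(\partial^\alpha s)\frac{x^\alpha}{\alpha!},
$$
is an $\mathbb{R}$-algebra homomorphism that commutes with the partial derivatives. It therefore sends our formal solution to another one, for which $A(0)=\lambda(A)>A_0$. This is a contradiction.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:1.2}]
Suppose that $M$ is not totally geodesic, and normalize it by \eqref{eqn:einstein}. By Lemma \ref{lemma:6.2}, some formal solution realizes the maximum $A_0$ of $A(0)$. For this solution, Lemma \ref{lemma:6.1} and Proposition \ref{prop:6.3} give
$$
\tfrac23A_0\leq\Delta A(0)\leq0.
$$
Hence $A(0)=0$ for every formal solution. Applying this to the Taylor series of $M$ at each of its points, we obtain $Q=0$. The theorem now follows from Lemma \ref{lemma:3.4}.
\end{proof}

\begin{thebibliography}{99}

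\bibitem{ALVW} M. Anti\'c, H. Li, L. Vrancken and X. Wang, \emph{Affine hypersurfaces with constant sectional curvature}, Pacific J. Math. \textbf{310} (2021), 275--302.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, Berlin, 1998.

\bibitem{CDVV} B.-Y. Chen, F. Dillen, L. Verstraelen and L. Vrancken, \emph{An exotic totally real minimal immersion of $S^3$ in $\mathbb{C}P^3$ and its characterisation}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{126} (1996), 153--165.

\bibitem{CO} B.-Y. Chen and K. Ogiue, \emph{On totally real submanifolds}, Trans. Amer. Math. Soc. \textbf{193} (1974), 257--266.

\bibitem{CHMV1} X. Cheng, Z. Hu, M. Moruz and L. Vrancken, \emph{On product affine hyperspheres in $\mathbb{R}^{n+1}$}, arXiv:1812.07901.

\bibitem{CHMV2} X. Cheng, Z. Hu, M. Moruz and L. Vrancken, \emph{On product minimal Lagrangian submanifolds in complex space forms}, arXiv:1912.05331.

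\bibitem{DLVW} F. Dillen, H. Li, L. Vrancken and X. Wang, \emph{Lagrangian submanifolds in complex projective space with parallel second fundamental form}, Pacific J. Math. \textbf{255} (2012), 79--115.

\bibitem{DS} A. J. Di Scala, \emph{Minimal immersions of K\"ahler manifolds into Euclidean spaces}, Bull. London Math. Soc. \textbf{35} (2003), 825--827.

\bibitem{E} N. Ejiri, \emph{Totally real minimal immersions of $n$-dimensional real space forms into $n$-dimensional complex space forms}, Proc. Amer. Math. Soc. \textbf{84} (1982), 243--246.

\bibitem{HLV} Z. Hu, H. Li and L. Vrancken, \emph{On four-dimensional Einstein affine hyperspheres}, Differential Geom. Appl. \textbf{50} (2017), 20--33.

\bibitem{HLX} Z. Hu, M. Li and C. Xing, \emph{On $C$-totally real minimal submanifolds of the Sasakian space forms with parallel Ricci tensor}, Rev. R. Acad. Cienc. Exactas F\'is. Nat. Ser. A Mat. \textbf{116} (2022).

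\bibitem{LVWY} H. Li, L. Vrancken, X. Wang and Z. Yao, \emph{Hypersurfaces of $\mathbb{H}^2\times\mathbb{H}^2$ with constant sectional curvature}, arXiv:2606.24686.

\bibitem{MRU} S. Montiel, A. Ros and F. Urbano, \emph{Curvature pinching and eigenvalue rigidity for minimal submanifolds}, Math. Z. \textbf{191} (1986), 537--548.

\bibitem{N} H. Naitoh, \emph{Totally real parallel submanifolds in $P^n(c)$}, Tokyo J. Math. \textbf{4} (1981), 279--306.

\bibitem{O} Y. Ohnita, \emph{Totally real submanifolds with nonnegative sectional curvature}, Proc. Amer. Math. Soc. \textbf{97} (1986), 474--478.

\bibitem{PT} C.-K. Peng and C.-L. Terng, \emph{Minimal hypersurfaces of spheres with constant scalar curvature}, in: Seminar on Minimal Submanifolds, Ann. of Math. Stud. \textbf{103}, Princeton Univ. Press, 1983, 177--198.

\bibitem{T} M. Tressl, \emph{A structure theorem for differential algebras}, in: Differential Galois Theory, Banach Center Publ. \textbf{58} (2002), 201--206.

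\bibitem{U} F. Urbano, \emph{Nonnegatively curved totally real submanifolds}, Math. Ann. \textbf{273} (1986), 345--348.

\end{thebibliography}

\end{document}
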